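\documentclass[preprint,12pt,authoryear]{elsarticle}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{lmodern}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage{float}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{A.\arabic{lemma}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{frontmatter}

\title{Covering Space with Balls of Bounded Size Ratio: Thresholds and Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Equal balls cover $n$-dimensional space only with a density of order at least $n$, whereas balls of arbitrary sizes cover it with a density close to one. We determine how the transition takes place when the number of different radii is unrestricted but their ratio is at most $n^\alpha$. It is a staircase, with one step at each multiple of $\alpha=1/2$. For every density $\lambda$ and every $\alpha$ between two steps, we obtain the exact limit, as $n\to\infty$, of the smallest share of space left uncovered. This share is $e^{-\lambda}$ for all $\alpha<1/2$, so that in this range no choice of radii improves on equal balls placed at random. At $\lambda=1$ it falls from $0.368$ to $0.264$ at the first step and to $0.212$ at the second. For complete coverings, the least density is polynomial in $n$ for $\alpha<1/2$, of order $\ln n$ for $1/2<\alpha<1$, and asymptotic to the $j$-fold iterated logarithm of $n$ for $j/2<\alpha<(j+1)/2$, $j\ge2$. The ratio needed for a covering of bounded density is $n^{\frac12\log^*n+O(1)}$. The lower bounds follow from a maximum principle for the heat equation.
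\end{abstract}

\end{frontmatter}

\section{Introduction}

Covering theory investigates how economically copies of a body can be arranged so as to leave little or none of the space empty. The cost of an arrangement is its density, the average number of copies that contain a point.

For equal balls in $\R^n$ this cost is high. Every covering has density at least $(e^{-3/2}+o(1))\,n$ \citep{cfr}. Coverings of density $(1+o(1))\,n\ln n$ were constructed by \citet{rogers}, and \citet{dumer} halved the constant. Partial coverings are wasteful too. Balls placed at random with density $\lambda$ leave a share $e^{-\lambda}$ of the space uncovered, and \citet{efr} proved that, in high dimensions, no arrangement of equal balls with density one covers more than about $92.3\%$ of it. \citet{hk} showed that the random value is asymptotically optimal for antipodal pairs of equal caps on a sphere, when the number of caps tends to infinity and is $\exp(o(\sqrt n))$.

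The waste disappears when the radii are free, because the holes left by large balls can be filled with smaller ones (see \citealp{fnn}, for coverings by homothets of different sizes). The classical way to interpolate between the two situations is to confine the radii to a given interval, a problem studied in the plane by \citet{ftm}. To our knowledge, two basic questions about it have remained unanswered in high dimensions. How unequal must the balls be before they do substantially better than equal ones? And how does the optimum depend on the ratio of the radii beyond that point? The dependence is not obvious even for a bounded ratio: doubling a radius multiplies the volume by $2^n$, so such a family already contains balls on very different scales of volume.

This paper addresses both questions for ratios $n^\alpha$. Its contributions are the following.
\begin{enumerate}[label=\roman*),leftmargin=*,itemsep=0pt,topsep=2pt]
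\item We prove a reduction inequality, by which any band of radii of ratio $n^{1/2-o(1)}$ is worth no more than one layer of equal random balls (\S\ref{s:red}).
\item We solve the partial covering problem asymptotically, for every density and every $\alpha$ that is not a positive multiple of $1/2$ (\S\ref{s:partial}).
\item For the same exponents, we determine the order of the least covering density when $\alpha>1/2$, and its asymptotic value when $\alpha>1$ (\S\ref{s:cover}).
\item We find the ratio at which coverings of bounded density become possible (\S\ref{s:bounded}).
\end{enumerate}
The answer to the first question is a ratio of $n^{1/2+o(1)}$. The answer to the second is that each further factor of this size replaces the covering density by its logarithm. For complete coverings with $\alpha<1$ our upper and lower bounds do not fully match, and Section~\ref{s:disc} states what remains open.

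Section~\ref{s:methods} introduces the notation, the construction and the reduction inequality. Section~\ref{s:results} states the three theorems, and Section~\ref{s:disc} discusses them. All proofs are given in Supplementary Material~A, at the end of the paper.

\section{Methods}\label{s:methods}

\subsection{Notation and what one random layer achieves}\label{s:not}

An arrangement is a finite family of closed balls in $\R^n$, repeated periodically by a lattice. Its density $\theta$ is the total volume of the finite family divided by the volume of a fundamental cell. Its vacancy $u$ is the share of the cell that belongs to no ball, and its ratio is its largest radius divided by its smallest. We write
\begin{align*}
U(n,R,\lambda)&=\inf\{u:\ \text{ratio}\le R,\ \theta\le\lambda\},\\
\Theta(n,R)&=\inf\{\theta:\ \text{ratio}\le R,\ \text{the balls cover }\R^n\}.
\end{align*}
Periodicity is only a convenience. Given a non-periodic family with bounded radii, one can repeat periodically the balls that meet a large cube.

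Throughout, $n$ is sufficiently large, $C$ denotes absolute constants, and
\[
L=\ln n,\qquad \eta=L^{-3},\qquad q=\sqrt n\,L^4 .
\]
The $j$-fold iterated logarithm is $\ln^{(j)}$, and $\log^*n$ is the least $j$ with $\ln^{(j)}n\le1$.

It is useful to charge a price $w\ge1$ per unit of uncovered volume. The least total cost is
\[
K(R,w)=\inf\{\theta+wu:\ \text{ratio}\le R\}.
\]
The empty arrangement is always allowed, and it is the only one when $R<1$, so that $K(R,w)=w$ in that case. A layer of equal random balls of density $\mu$ has expected cost $\mu+we^{-\mu}$. The minimum, attained at $\mu=\ln w$, is
\begin{equation}\label{e:F}
F(w)=\min_{\mu\ge0}\,(\mu+we^{-\mu})=1+\ln w .
\end{equation}
Let $w_i=F^i(w)$ be the iterates of $F$, with $w_0=w$, and put
\begin{equation}\label{e:param}
v_k(w)=(F^k)'(w)=\frac1{w_0w_1\cdots w_{k-1}},\qquad
\lambda_k(w)=w_k-w\,v_k(w).
\end{equation}
For $k\ge1$ the function $F^k$ is strictly concave and unbounded, and $wv_k(w)\le1$. Hence $\lambda_k$ increases continuously from $0$ to $\infty$ on $[1,\infty)$, and the relation
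\begin{equation}\label{e:uk}
u_k\big(\lambda_k(w)\big)=v_k(w)
\end{equation}
defines a continuous function $u_k$ on $[0,\infty)$. In particular, $u_1(\lambda)=e^{-\lambda}$.

\subsection{First tool: filling the holes in layers}\label{s:fill}

Algorithm~\ref{a:layers} places random balls and then fills the remaining holes, following the principle of \citet{rogers}. Its consecutive radii differ by a factor only slightly above $\sqrt n$. This suffices because a ball of radius $r/q$ has almost all its volume within distance $o(r/n)$ of any given hyperplane through its centre, while the volume of a ball of radius $r$ is spread over a shell of width about $r/n$. The centre of the small ball therefore predicts whether the bulk of that ball is already covered.

\begin{algorithm}[H]
\caption{Layered arrangement with $k$ layers and price $w$.}\label{a:layers}
\begin{algorithmic}[1]
\REQUIRE a cubic torus of side at least $4$
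\FOR{$i=1,\dots,k$}
\STATE $r_i\leftarrow q^{1-i}$ and $\mu_i\leftarrow\ln w_{k-i}$
\STATE draw an independent Poisson family of balls of radius $r_i$ and expected density $\mu_i$
\STATE define the core of each of these balls as the concentric ball of radius $(1-\eta/n)r_i$
\ENDFOR
\RETURN the balls whose centre lies in no core drawn in an earlier layer
\end{algorithmic}
\end{algorithm}

\begin{proposition}[construction]\label{p:build}
Let $1\le k\le L^{1/4}$.
\begin{enumerate}[label=(\alph*),leftmargin=*,itemsep=1pt]
\item For $1\le w\le n^2$, the output of Algorithm~\ref{a:layers} has ratio at most $q^{k-1}$ and satisfies
\[
\E\theta\le(1+C/L)\,\lambda_k(w),\qquad \E u\le v_k(w)+n^{-3}.
\]
\item Uniformly in $k$, $\;\Theta(n,2q^k)\le(1+o(1))\,F^k(nL^2)$.
\end{enumerate}
\end{proposition}

\subsection{Second tool: removing a band of radii}\label{s:red}

The main step of the paper is a converse to this construction. It applies to every arrangement, whatever the number of its radii and whether or not there are gaps between them.

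\begin{proposition}[reduction]\label{p:red}
Let $1\le W\le n/L^{12}$ and $\rho=\sqrt{n/W}\,e^{-\sqrt L}$. For all $R>0$ and $w\ge1$,
\begin{equation}\label{e:red}
K\big(R/\rho,\,F(w)\big)\le(1+L^{-1/3})\,K(R,w)+w\,e^{-W}.
\end{equation}
\end{proposition}

The proof smooths the indicator of the uncovered set by the heat flow and bounds the result from below by $e^{-\Lambda}-e^{-W}$, where $\Lambda$ is a sum of one barrier function per ball. Each barrier is initially infinite inside its ball. Once the flow has run for long enough, relative to the radius, the barrier is replaced by an ordinary solution of the heat equation, whose integral is essentially the volume of the ball. Finitely many barriers of the first kind obstruct diffusion in only a few directions. The resulting error for barriers of the second kind is controlled by their curvature, and this is what limits the band to a ratio of about $\sqrt n$.

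Several ingredients have precedents. Lower bounds for the Gaussian measure of an intersection by a product go back to \citet{sidak}, whose inequality \citet{hk} applied to partial coverings. Our barrier is built from a truncated Gaussian parametrised by its mean, and the idea of replacing symmetry by a condition on barycentres appears in \citet{sw} and \citet{nt}. Diffusing away from the directions of nearly tight constraints is the idea of \citet{lm}. The doubling of variables in our maximum principle is standard in the theory of viscosity solutions \citep{cil}. The proofs below do not use the results of these papers.

\section{Results}\label{s:results}

\subsection{Partial coverings}\label{s:partial}

\begin{theorem}[least vacancy]\label{t:partial}
Fix $\lambda>0$ and $\alpha\ge0$ such that $2\alpha$ is not a positive integer, and let $k=\lfloor2\alpha\rfloor+1$. Then
\[
\lim_{n\to\infty}U(n,n^\alpha,\lambda)=u_k(\lambda),
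\]
where $u_k$ is defined by Equations~\eqref{e:param} and~\eqref{e:uk}. In particular, the limit is $e^{-\lambda}$ for $0\le\alpha<1/2$.
\end{theorem}

Table~\ref{tab:u} gives the first values. The limit is constant between consecutive multiples of $1/2$, so an increase of the ratio by a power of $n$ can bring no gain at all.

\begin{table}[H]
\centering\small
\begin{tabular}{@{}lccc@{}}\toprule
Density & $0\le\alpha<1/2$ & $1/2<\alpha<1$ & $1<\alpha<3/2$\\ \midrule
$\lambda=1$ & $0.368$ & $0.264$ & $0.212$\\
$\lambda=2$ & $0.135$ & $0.021$ & $0.0002$\\ \bottomrule
\end{tabular}
\caption{Limit of the least vacancy of arrangements with ratio at most $n^\alpha$ (rounded values of $u_1$, $u_2$ and $u_3$).}\label{tab:u}
\end{table}

\subsection{Complete coverings}\label{s:cover}

\begin{theorem}[least covering density]\label{t:cover}
Fix $\alpha\ge0$ and let $n\to\infty$.
\begin{enumerate}[label=(\alph*),leftmargin=*,itemsep=1pt]
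\item If $\alpha<1/2$, then $\Theta(n,n^\alpha)\ge n^{1-2\alpha-o(1)}$.
\item If $1/2<\alpha<1$, then
\[
(2-2\alpha-o(1))\ln n\le\Theta(n,n^\alpha)\le(1+o(1))\ln n .
\]
\item If $j/2<\alpha<(j+1)/2$ for an integer $j\ge2$, then
\[
\Theta(n,n^\alpha)=(1+o(1))\ln^{(j)}n .
\]
\end{enumerate}
\end{theorem}

In case~(a) the covering of \citet{rogers} gives the upper bound $(1+o(1))\,n\ln n$, so the density is polynomial in $n$ throughout that range.

\subsection{Coverings of bounded density}\label{s:bounded}

\begin{theorem}[ratio for bounded density]\label{t:bounded}
For every $D>1$ there is a constant $c_D$ such that, for all large $n$,
\[
\Theta\big(n,\,n^{\frac12\log^*n-c_D}\big)>D
\qquad\text{and}\qquad
\Theta\big(n,\,n^{\frac12\log^*n+c_D}\big)<D .
\]
\end{theorem}

\section{Discussion and conclusions}\label{s:disc}

The aim of this paper was to quantify the advantage of unequal balls in high dimensions. The two tools describe the same recursion from opposite sides. Algorithm~\ref{a:layers} spends a factor $n^{1/2+o(1)}$ of the ratio to replace the price $w$ by $1+\ln w$, and Proposition~\ref{p:red} shows that a factor $n^{1/2-o(1)}$ cannot buy more at any polynomial price.

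Two consequences deserve mention. First, the relevant unit of scale is a factor $\sqrt n$ in the radius, although this is a factor $n^{n/2}$ in the volume. Second, the asymptotic covering density can be determined for $\alpha>1$ without knowing its order for equal balls, because two logarithms erase any polynomial uncertainty.

Two gaps remain. For complete coverings with $\alpha<1$ we have not determined the exponent in Theorem~\ref{t:cover}(a) when $\alpha>0$, nor the constant in Theorem~\ref{t:cover}(b). We expect both to equal one. In addition, the steps are located only up to factors $n^{o(1)}$ in the ratio, and the behaviour inside these windows, which contain the excluded exponents, is not described by our results.

\appendix
\section*{Supplementary Material A: Proofs}

\subsection*{A.1. Proof of Proposition~\ref{p:build}}

For a ball $B$ of radius $r$, let $B^\pm$ be the concentric balls of radii $(1\pm\eta/n)r$. Put $p=2e^{-L^2/128}$, which is smaller than any fixed power of $1/n$ for large $n$.

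\begin{lemma}\label{l:shift}
Let $B$ have radius $r$, and let $y$ be uniform in a ball of radius at most $r/q$ centred at the origin. For a fixed point $z$, each of the following events has probability at most $p$: $z+y\notin B$, if $z\in B^-$; $z+y\notin B^+$, if $z\in B$; and $z+y\in B$, if $z\notin B^+$.
\end{lemma}

\begin{proof}
Centre $B$ at the origin. Each event requires $|z|\le2r$ and $\big||z+y|^2-|z|^2\big|\ge\eta r^2/n$. Since $|y|^2\le\eta r^2/(2n)$, the component of $y$ along $z$ must be at least $\eta r/(8n)$ in absolute value. The part of the unit ball beyond a hyperplane at distance $h\le1$ from the centre lies in a ball of radius $\sqrt{1-h^2}$, so its relative volume is at most $e^{-nh^2/2}$. Take $h=\eta q/(8n)=L/(8\sqrt n)$.
\end{proof}

\paragraph*{Part (a)}
Let $\bar\mu=\sum_i\mu_i$. Then $\bar\mu\le2L+k\ln(1+2L)\le3L$ and $e^{-\bar\mu}=v_k(w)$. Induction on $k$, using $\ln w_{k-1}+1=w_k$, gives
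\[
\sum_{i=1}^k\mu_i\,e^{-(\mu_1+\dots+\mu_{i-1})}+we^{-\bar\mu}=w_k ,
\]
so the sum on the left equals $\lambda_k(w)$. A ball of layer $i$ is retained with probability at most $\exp\{-(1-\eta)(\mu_1+\dots+\mu_{i-1})\}$. Hence $\E\theta\le e^{\eta\bar\mu}\lambda_k(w)$.

Suppose that a point $x$ is uncovered. Either it lies in no drawn ball, which has probability $v_k(w)$, or there is a first layer with a drawn ball $B_1\ni x$. In the second case $B_1$ was discarded, so its centre lies in the core of a ball $B_0$ of an earlier layer, and $x\notin B_0$. By Lemma~\ref{l:shift}, the expected number of such pairs $(B_0,B_1)$ is at most $\bar\mu^2p\le n^{-3}$.

\paragraph*{Part (b)}
Run the algorithm with $w=nL^2$ on the torus of side $4$, and let $H$ be the uncovered set. Put $r_{k+1}=q^{-k}$ and $\delta=\eta r_{k+1}/n$. A cubic grid provides a $\delta$-net $\mathcal N$ of the torus with $\ln|\mathcal N|\le CnkL\le w/4$.

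Let $y$ be uniform in the ball of radius $r_{k+1}$ about the origin. For $x\in\mathcal N$ put
\[
Z(x)=\sum_{B\text{ drawn}:\ x\notin B^+}\Pr\nolimits_y[x+y\in B].
\]
By Lemma~\ref{l:shift}, every term is at most $p$. Integrating first over the centre of $B$, the same lemma gives $\E Z(x)\le\bar\mu p$. The exponential formula for Poisson processes and the inequality $e^h-1\le2h$ on $[0,1]$ yield
\[
\Pr[Z(x)>1/2]\le e^{-1/(2p)}\,\E e^{Z(x)/p}\le\exp\{2\bar\mu-1/(2p)\}.
\]
With probability $1-o(1)$, therefore, $Z\le1/2$ on all of $\mathcal N$. In that event, every $x\in\mathcal N$ either lies in $B^+$ for a retained ball $B$, or has at least half of its ball of radius $r_{k+1}$ inside $H$.

Replace each retained $B$ by $B^+$. Draw a further Poisson family of radius $r_{k+1}$ and density $w$, and keep the balls centred in $H$. A net point of the second kind remains uncovered with probability at most $e^{-w/2}$. Thus $\mathcal N$ is covered with probability $1-o(1)$, and increasing all radii by $\delta$ then covers the torus. The ratio is at most $2q^k$, and by part~(a) the expected density is at most
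\[
e^{2\eta}(\E\theta+w\,\E u)\le(1+o(1))F^k(w).
\]
Conditioning on an event of probability $1-o(1)$ changes this bound by a factor $1+o(1)$, which proves~(b). \qed

\subsection*{A.2. The barrier profile}

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function, and let $Q=1-\Phi$. For $z\in\R$ put
\[
\ell=\varphi(z)/\Phi(z),\qquad a=z+\ell .
\]
If $X$ is standard normal, then conditionally on $X\le z$ the variable $z-X$ has mean $a$ and variance $1-a\ell$. Hence $a>0$ and $0<a\ell<1$. Differentiation gives
\[
\frac{d\ell}{dz}=-a\ell,\qquad\frac{da}{dz}=1-a\ell .
\]
For $z<0$ the conditional law of $z-X$ is stochastically dominated by the exponential law of rate $|z|$. So $a\to0$ and $a\ell\to1$ as $z\to-\infty$. The map $z\mapsto a$ is therefore a diffeomorphism onto $(0,\infty)$, and we regard $\ell$ as a function of $a$. Define
\[
\psi(a)=\int_a^\infty\ell(b)\,db\quad(a>0),\qquad\psi(a)=+\infty\quad(a\le0).
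\]

\begin{lemma}\label{l:psi}\leavevmode
\begin{enumerate}[label=(\alph*),leftmargin=*,itemsep=1pt]
\item On $(0,\infty)$, $\psi$ is smooth, decreasing and convex, with $\psi(0+)=\infty$ and $\psi''/(1+\psi'')=a\ell$.
\item For $a\ge1$, both $\ell/\varphi(a)$ and $\psi/Q(a)$ lie in $[1,\,1+Ca\varphi(a)]$, and $\ell\le Ca\psi$.
\item For all $a>0$, $\;a\ell\le C(1+a^2)\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a\ge1$ then $z>0$, because $z=0$ gives $a=\sqrt{2/\pi}$. The identity
\[
\ell/\varphi(a)=\exp(a\ell-\ell^2/2)/\Phi(z)
\]
then shows that $1\le\ell/\varphi(a)\le2e$. Substituting this bound into the same identity, together with $Q(z)\le C\varphi(z)\le C\ell$, gives the first estimate in~(b). The second follows by integration, since $a\varphi(a)$ decreases on $[1,\infty)$. The third follows from $\varphi(a)\le CaQ(a)$.

In particular $\psi$ is finite on $(0,\infty)$. We have $\psi'=-\ell$ and $\psi''=a\ell/(1-a\ell)$, and $\ell\sim1/a$ as $a\to0$. This proves~(a). Part~(c) follows from~(b) for $a\ge1$, and from $a\ell<1$ and $\psi\ge\psi(1)$ for $a\le1$.
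\end{proof}

\subsection*{A.3. The barrier of a ball}

Let $P_\tau$ denote convolution with the centred Gaussian density of covariance $\tau I$, and put $\gamma=1+\eta$. Fix $W$ as in Proposition~\ref{p:red}. For a ball $B$ with centre $c$, radius $r$ and volume $|B|$, write $d=|x-c|$ and
\[
t(x)=n\Big(\frac{\tilde d}{r}-1\Big),\qquad
\tilde d=\begin{cases}d,&d\ge r/2,\\ d^2/r+r/4,&d\le r/2.\end{cases}
\]
The function $t$ is $C^{1,1}$, and $\nabla^2t\preceq(2n/r^2)I$ almost everywhere. Since $\tilde d\ge d$, the set $\{t\le h\}$ has volume at most $e^h|B|$. Consequently, for every non-increasing $f\ge0$,
\begin{equation}\label{e:vol}
\int_{\R^n}f(t(x))\,dx\le|B|\int_\R f(t)\,e^t\,dt .
\end{equation}
The inequality also holds for every $f\ge0$ supported in $[-n/2,\infty)$, with an additional factor $2$, because there the volume element is $|B|(1+t/n)^{n-1}dt$.

At time $\tau>0$ the age of $B$ is $s=n^2\tau/r^2$. We call $B$ young if $s<L^2$ and old otherwise. The barrier of a young ball is
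\begin{equation}\label{e:young}
\Psi_B(x,\tau)=\gamma^2\psi(a),\qquad a=\frac{t(x)+(1-\eta)s/2}{\gamma\sqrt s}.
\end{equation}
Wherever it is finite, $t>-L^2/2$, so that $\tilde d=d$ and the barrier is smooth. For $s\le L^2$ and a standard normal $X$,
\begin{equation}\label{e:gauss}
\int_\R Q(a)\,e^t\,dt=\E\,e^{\gamma\sqrt s\,X-(1-\eta)s/2}\le e^{2\eta s}\le e^{2/L}.
\end{equation}

\begin{lemma}\label{l:f}
Let $a$ be given by~\eqref{e:young} with $s=L^2$, as a function of $t$. There is a convex, decreasing, exponentially decaying $C^{1,1}$ function $f$ on $\R$ such that
\[
f\ge\min\{\gamma^2\psi(a),W\},\qquad -f'\le L^2f,\qquad\int_\R f(t)e^t\,dt\le1+C/L .
\]
\end{lemma}

\begin{proof}
Take $f=f_1+f_2$. Here $f_1=\gamma^2\psi(a)$ for $a\ge1$, continued by its tangent line for $a\le1$, and $f_2(t)=W\chi(t+L^2/4)$, where $\chi(h)=e^{-2h}$ for $h\ge0$ and $\chi(h)=1-2h$ for $h\le0$. If $a\le1$ then $t\le-L^2/4$, so $f_2\ge W$. This proves the first inequality.

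We have $-f_2'\le2f_2$. For $a\le L^2$, Lemma~\ref{l:psi}(b) gives $-f_1'\le CLf_1$. For $a\ge L^2$ we have $t+L^2/4\le\gamma aL$, and therefore $-f_1'\le C\varphi(a)\le e^{-2\gamma aL}\le f_2$. This proves the second inequality.

Finally, $\int f_2e^t\,dt=4We^{-L^2/4}$. Where $a\le L/4$ we have $t\le-L^2/5$ and $f_1\le C(1+|t|)$, so this range contributes $o(1/L)$. Where $a\ge L/4$ we have $f_1\le\gamma^2(1+1/L)Q(a)$, and~\eqref{e:gauss} applies.
\end{proof}

The ball becomes old at time $\tau_B=L^2r^2/n^2$. From then on we define
\[
\Psi_B(\cdot,\tau)=P_{\tau-\tau_B}(f\circ t).
\]
Almost everywhere,
\[
\nabla^2(f\circ t)=f''\,\nabla t\,\nabla t^{\top}+f'\,\nabla^2t\succeq-\frac{2L^2n}{r^2}(f\circ t)\,I .
\]
This linear inequality is preserved by convolution. Hence, for $\tau>\tau_B$,
\begin{equation}\label{e:old}
2\partial_\tau\Psi_B=\Delta\Psi_B,\qquad
\nabla^2\Psi_B\succeq-\frac{2L^2n}{r^2}\Psi_BI,\qquad
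\int\Psi_B\,dx\le\Big(1+\frac CL\Big)|B|,
\end{equation}
and the last bound also holds at $\tau=\tau_B$.

\subsection*{A.4. The maximum principle}

Fix an arrangement whose radii lie in $[1,R]$, and let $H$ be its uncovered set. Put
\[
\Lambda(x,\tau)=\sum_B\Psi_B(x,\tau),\qquad\tau_*=\frac1{2L^5nW}.
\]
The sum runs over all periodic copies. The barriers and their derivatives decay at least exponentially, so $\Lambda$ is smooth wherever it is finite, except at the finitely many times $\tau_B$. Below, $\|\cdot\|$ is the Frobenius norm.

\begin{lemma}\label{l:key}
Let $0<\tau\le\tau_*$ and $\Lambda(m,\tau)\le W$. There is a symmetric matrix $A$ such that, at $(m,\tau)$,
\begin{equation}\label{e:key}
2\tau\,\partial_\tau\Lambda\ge\tau\tr(A\,\nabla^2\Lambda\,A)+\|I-A\|^2 .
\end{equation}
Here balls of age exactly $L^2$ are treated as young, and $\partial_\tau$ is the left derivative.
\end{lemma}

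\begin{proof}
For a young ball let $\nu=(m-c)/d$. In terms of $d$ and $\tau$,
\[
a=\frac{d-r+(1-\eta)n\tau/(2r)}{\gamma\sqrt\tau}.
\]
Differentiating~\eqref{e:young} gives
\begin{align}
2\tau\,\partial_\tau\Psi_B&=\gamma^2a\ell-\gamma(1-\eta)\ell\sqrt s,\label{e:dt}\\
\tau\nabla^2\Psi_B&=\psi''\,\nu\nu^\top-\gamma\ell\sqrt s\,\frac r{nd}\,(I-\nu\nu^\top).\label{e:dx}
\end{align}
Call a young ball near if $a\le L^4$ and far otherwise. Define
\[
M=\sum_{\text{near}}\psi''\,\nu\nu^\top,\qquad A=(I+M)^{-1},\qquad T=\sum_{\text{near}}a\ell .
\]
Then $0\prec A\preceq I$.

If $0\prec A_0\preceq I$ and $h\ge0$, the Sherman--Morrison formula gives
\[
\tr A_0-\tr(A_0^{-1}+h\nu\nu^\top)^{-1}
=\frac{h\,\nu^\top A_0^2\nu}{1+h\,\nu^\top A_0\nu}\le\frac h{1+h}.
\]
Adding the near balls one at a time and using Lemma~\ref{l:psi}(a), we obtain $\tr(I-A)\le T$. Diagonalising $M$ then shows that
\begin{equation}\label{e:trace}
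\tr(AMA)+\|I-A\|^2=\tr(I-A)\le T,\qquad\tr(I-A^2)\le2T .
\end{equation}
By Lemma~\ref{l:psi}(c), $T\le CL^8W\le\eta n/4$.

\emph{Near balls.} For these, $d/r\le1+\gamma L^5/n$ and
\[
\tr\big(A(I-\nu\nu^\top)A\big)\ge n-2T-1\ge(1-\eta)\,nd/r .
\]
Equations~\eqref{e:dt}--\eqref{e:trace} therefore give
\begin{equation}\label{e:near}
\sum_{\text{near}}\big[2\tau\,\partial_\tau\Psi_B-\tau\tr(A\nabla^2\Psi_BA)\big]-\|I-A\|^2\ge(\gamma^2-1)T\ge2\eta T .
\end{equation}

\emph{Far balls.} For these, $\sqrt s\le L\le\eta a$, so~\eqref{e:dt} is at least $\gamma a\ell$. By Lemma~\ref{l:psi}(b), $a\ell\le\eta/2$. Dropping the negative semidefinite term in~\eqref{e:dx}, we get
\[
\tau\tr(A\nabla^2\Psi_BA)\le\psi''=\frac{a\ell}{1-a\ell}\le\gamma a\ell\le2\tau\,\partial_\tau\Psi_B .
\]

\emph{Old balls.} Let $N=\tau\sum_{\text{old}}\nabla^2\Psi_B$. All radii are at least one, so~\eqref{e:old} gives $N\succeq-2L^2n\tau WI\succeq-\eta I$. Hence
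\begin{align*}
\tr(ANA)&=\tr\big(A(N+\eta I)A\big)-\eta\tr A^2\\
&\le\tr N+\eta\tr(I-A^2)\le2\tau\sum_{\text{old}}\partial_\tau\Psi_B+2\eta T .
\end{align*}
The surplus in~\eqref{e:near} absorbs the term $2\eta T$, and~\eqref{e:key} follows.
\end{proof}

\begin{lemma}\label{l:max}
For all $x\in\R^n$ and $0<\tau\le\tau_*$,
\[
P_\tau\ind_H(x)+e^{-W}\ge e^{-\Lambda(x,\tau)} .
\]
\end{lemma}

\begin{proof}
For $0<\varepsilon<1$, let $H_\varepsilon$ be the set left uncovered when every radius is decreased by $\varepsilon$. Put $V=P_\tau\ind_{H_\varepsilon}+e^{-W}$ and
\[
G(x,m,\tau)=\ln V(x,\tau)+\frac{|x-m|^2}{2\tau}+\Lambda(m,\tau).
\]
We prove that $G\ge0$. The lemma then follows by taking $m=x$ and letting $\varepsilon\to0$, since the boundaries of the balls have measure zero. As $\ln V\ge-W$,
\begin{equation}\label{e:neg}
G<0\quad\text{implies}\quad\Lambda(m,\tau)<W\ \text{ and }\ |x-m|^2<2\tau W .
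\end{equation}

\emph{Small times.} If $\tau$ is small, all balls are young, and $\Lambda(m,\tau)<\infty$ forces $|m-c|>r-n\tau/2$ for every ball. So $H_\varepsilon$ contains the ball of radius $\varepsilon/2$ about $m$. For pairs $(x,m)$ satisfying the two inequalities in~\eqref{e:neg}, $P_\tau\ind_{H_\varepsilon}(x)$ thus tends to one uniformly as $\tau\to0$. Then $V(x,\tau)\ge1$, which is incompatible with $G<0$. Hence $G\ge0$ for all sufficiently small $\tau$.

\emph{Times at which balls become old.} By Lemma~\ref{l:f}, the new value of $\Lambda$ is at least the minimum of $W$ and the value given by the young barriers. By~\eqref{e:neg}, the inequality $G\ge0$ survives the change.

\emph{Times in between.} Let $[\tau_0,\tau_1]\subset(0,\tau_*]$ contain no $\tau_B$ in its interior, and use on the whole interval the barriers that are in force in its interior. Suppose that $G\ge0$ at $\tau_0$ but $G<0$ somewhere in the interval. For a small $\zeta>0$, the function $G+\zeta(\tau-\tau_0)$ also takes a negative value. It is lower semicontinuous, invariant under simultaneous lattice translations of $x$ and $m$, and tends to infinity with $|x-m|$. It therefore attains a negative minimum at some $(x,m,\tau)$ with $\tau>\tau_0$.

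At this point $\Lambda<W$, the function $G$ is smooth, and $\partial_\tau G\le-\zeta$. The first-order condition in $x$ is $\nabla\ln V=-(x-m)/\tau$. Since $2\partial_\tau\ln V=\Delta\ln V+|\nabla\ln V|^2$, it gives
\[
2\tau\,\partial_\tau G=\tau\Delta\ln V+2\tau\,\partial_\tau\Lambda .
\]
Let $A$ be the matrix of Lemma~\ref{l:key}. The second derivative of $G$ in each direction $(\xi,A\xi)$ of the variables $(x,m)$ is non-negative. Summing over an orthonormal basis of vectors $\xi$,
\[
\tau\Delta\ln V+\|I-A\|^2+\tau\tr(A\nabla^2\Lambda A)\ge0 .
\]
Together with~\eqref{e:key}, this yields $\partial_\tau G\ge0$, a contradiction.

Finitely many applications of the last two steps reach $\tau_*$.
\end{proof}

\subsection*{A.5. Proof of Proposition~\ref{p:red}}

It suffices to bound the left side of~\eqref{e:red} by $(1+L^{-1/3})(\theta+wu)+we^{-W}$ for every arrangement of ratio at most $R$. For the empty arrangement this follows from $F(w)\le w$. Otherwise, scale the radii into $[1,R]$ and use the notation of Section~A.4.

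Fix $\tau\le\tau_*$. Replace each young ball $B$ by the concentric ball $B'=\{a\le1\}$, whose radius is
\[
r'=r\Big(1+\frac{\gamma\sqrt s-(1-\eta)s/2}{n}\Big)\in[r/2,\,2r],
\]
and delete the old balls. Let $\theta'$, $u'$ and $H'$ be the density, vacancy and uncovered set of the new arrangement. Define the remainder
\[
\Gamma=\sum_{\text{young}}\Psi_B\,\ind_{\R^n\setminus B'}+\sum_{\text{old}}\Psi_B ,
\]
where the summand of a young ball is zero on $B'$, and let $\bar\Gamma$ be its spatial mean.

On $H'$ we have $\Lambda=\Gamma$. There, Lemma~\ref{l:max} and Equation~\eqref{e:F} give
\[
\Gamma+w\,(P_\tau\ind_H+e^{-W})\ge\Gamma+we^{-\Gamma}\ge F(w).
\]
The left side is non-negative everywhere, so averaging over space yields
\begin{equation}\label{e:avg}
F(w)\,u'\le\bar\Gamma+wu+we^{-W}.
\end{equation}

We next bound the contribution of one ball to $\theta'+\bar\Gamma$, relative to its contribution to $\theta$.
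\begin{itemize}[leftmargin=*,itemsep=1pt]
\item If $s\ge L^2$, it is at most $1+C/L$, by~\eqref{e:old}.
\item If $s<L^2$, it is at most $C$. Indeed $|B'|/|B|\le e^{\gamma\sqrt s-(1-\eta)s/2}\le C$, and the remainder is bounded using $\psi\le CQ$ on $[1,\infty)$, \eqref{e:vol} and~\eqref{e:gauss}.
\item If $s\le L^{-2}$, it is at most $1+C/L$. Indeed $|B'|/|B|\le e^{\gamma/L}$, and by the remark after~\eqref{e:vol} the remainder contributes at most
\[
2\gamma^3\sqrt s\int_1^\infty\psi(a)\,e^{\gamma a\sqrt s}\,da\le C\sqrt s .
\]
\end{itemize}
Choose $\ln\tau$ uniformly in $[\ln\tau_*-\sqrt L,\,\ln\tau_*]$. The age of a given ball lies in $[L^{-2},L^2]$ with probability at most $4\ln L/\sqrt L$. Some $\tau$ in this range therefore satisfies
\[
\theta'+\bar\Gamma\le(1+L^{-1/3})\,\theta .
\]
With~\eqref{e:avg}, this gives $\theta'+F(w)u'\le(1+L^{-1/3})\theta+wu+we^{-W}$.

It remains to bound the new ratio. Every young ball has
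\[
r>\frac{n\sqrt\tau}{L}\ge\sqrt{\frac n{2W}}\;L^{-7/2}e^{-\sqrt L/2}\ge4\rho .
\]
The new radii thus lie in $[2\rho,2R]$. The new arrangement is empty or has ratio at most $R/\rho$, which proves~\eqref{e:red}. \qed

\subsection*{A.6. Proofs of the theorems}

Let $\rho_1=\sqrt n\,e^{-\sqrt L}/L=n^{1/2-o(1)}$ be the value of $\rho$ for $W=L^2$. Apply Proposition~\ref{p:red} $k$ times with this $W$. If $w\le n$, all the prices are at most $n$, so each additive error is at most $ne^{-L^2}$. Since $K(R,w)=w$ for $R<1$, we obtain
\begin{equation}\label{e:iter}
K(R,w)\ge(1-o(1))\,F^k(w)\qquad\text{if }R<\rho_1^{\,k},
\end{equation}
uniformly for $0\le k\le L^{1/4}$ and $1\le w\le n$.

A covering has vacancy zero, so $\Theta(n,R)\ge K(R,w)$ for every $w$. Apply Proposition~\ref{p:red} once with $L^2\le W\le n/L^{12}$ and $w=e^{W/2}$, for which $F(w)\ge W/2$ and $we^{-W}=o(1)$, and then use~\eqref{e:iter}. This gives
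\begin{equation}\label{e:cov}
\Theta(n,R)\ge(1-o(1))\,F^j(W/2)\qquad\text{if }R<\rho_1^{\,j}\sqrt{n/W}\,e^{-\sqrt L},
\end{equation}
uniformly for $0\le j\le L^{1/4}$.

\begin{proof}[Proof of Theorem~\ref{t:partial}]
Choose $w$ with $\lambda_k(w)=\lambda$. Since $\alpha<k/2$, Equation~\eqref{e:iter} applies with $R=n^\alpha$. Every arrangement with this ratio and $\theta\le\lambda$ therefore has
\[
u\ge\frac{F^k(w)-\lambda}{w}-o(1)=u_k(\lambda)-o(1).
\]

Conversely, fix $0<\lambda'<\lambda$ and run Algorithm~\ref{a:layers} with the price for which $\lambda_k(w)=\lambda'$. The ratio is at most $q^{k-1}\le n^\alpha$, because either $k=1$ or $(k-1)/2<\alpha$. For fixed $n$ the construction has a bounded range of dependence, so the variances of $\theta$ and $u$ tend to zero as the side of the torus grows. By Proposition~\ref{p:build}(a), for large $n$ there is a realisation with $\theta\le\lambda$ and $u\le u_k(\lambda')+o(1)$. Let $\lambda'\uparrow\lambda$.
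\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cover}]
Put $j=\lfloor2\alpha\rfloor$, fix $0<b<j+1-2\alpha$, and take $W=n^b$. Then $b<1$, and the condition in~\eqref{e:cov} holds for $R=n^\alpha$ and large $n$. The quantity $F^j(n^b/2)$ equals $n^b/2$ for $j=0$, is asymptotic to $b\ln n$ for $j=1$, and is asymptotic to $\ln^{(j)}n$ for $j\ge2$. Letting $b\uparrow j+1-2\alpha$ proves the three lower bounds.

In cases~(b) and~(c), $2q^j\le n^\alpha$ for large $n$, and $F^j(nL^2)$ is asymptotic to $\ln^{(j)}n$. Proposition~\ref{p:build}(b) gives the upper bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bounded}]
Let $c$ be a large integer depending only on $D$.

For $j=\log^*n-c$ we have $F^j(L^2/2)\ge\ln^{(j+1)}n>2D$. By~\eqref{e:cov} with $W=L^2$, it follows that $\Theta(n,R)>D$ whenever $R<\rho_1^{\,j+1}=n^{(j+1)/2-o(1)}$.

For the other direction, note that $F(2y)\le2\ln y$ whenever $\ln y\ge2$, and that $F(nL^2)\le2L$. Hence at most $\log^*n$ iterations of $F$ bring $nL^2$ below $2e^2$. The iterates $F^i(2e^2)$ decrease to one. So for $k=\log^*n+c$ we have $F^k(nL^2)\le(1+D)/2$. Proposition~\ref{p:build}(b) then gives a covering of density less than $D$ with ratio at most $2q^k=n^{k/2+o(1)}$.
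\end{proof}

\end{document}
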